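\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\kk}{\mathbf k}
\newcommand{\length}{\operatorname{length}}
\newcommand{\step}[1]{\par\bigskip\noindent{\bf #1.}\par\nobreak\medskip}

\title{A hyperbolic quintic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hyperbolicity, entire curves, Ahlfors currents}
\subjclass[2020]{32Q45, 32C30, 32H30}

\begin{document}

\begin{abstract}
There are smooth Kobayashi hyperbolic surfaces of degree $5$ in $\PP^3(\C)$.
This degree is the lowest possible.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{entire curve} in a projective variety $X$ is a nonconstant holomorphic
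map $\C\to X$. By Brody's theorem \cite{Br}, $X$ is \emph{hyperbolic} in the
sense of Kobayashi exactly when it has no entire curve, and this is an open
condition on surfaces of a given degree in $\PP^3$. A surface of degree at most
$4$ always contains a rational or an elliptic curve. The sharp form of
Kobayashi's conjecture predicts that a general surface of degree at least $5$ is
hyperbolic, but it has been an open problem to find even one hyperbolic quintic
(see \cite{D4}). We find one near a union of five planes in general position.
Write their equations $x_1,\dots,x_5$ so that $x_1+\dots+x_5=0$.

\begin{theorem}
There is a form $s$ of degree $5$ such that the surface
$$X_t=(x_1x_2x_3x_4x_5=t\,s)\subset\PP^3$$
contains no entire curve for all small $t\neq0$. In particular the smooth
hyperbolic quintics form a nonempty open set.
\end{theorem}

The lowest degree reached so far was $6$, by Duval \cite{D1}, and there are
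examples in each higher degree \cite{CiZ}. So $\PP^3$ contains a hyperbolic
surface of degree $d$ if and only if $d\geq5$. A very general quintic was known
to have no rational or elliptic curve \cite{Xu} and to be algebraically
hyperbolic \cite{CR}, but this does not exclude transcendental curves. Jet
differentials do exclude them on general surfaces of large degree, at present
from degree $15$ on \cite{DE,Pa,CHLX}. The sharp bounds recently obtained for
almost all hypersurfaces \cite{GHX} require the dimension to be large. Zaidenberg
\cite{Za} asked whether a general linear deformation of five planes is
hyperbolic. Our deformation is a special one, and we make no claim about the
general quintic.

We start from the deformation method of Shiffman and Zaidenberg \cite{SZ}. As in
\cite{D1,D4} we build $s$ on one double line after the other, keeping its zeros
close to the triple points. With six planes Brody's lemma then suffices, because
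the complement of five lines is hyperbolic. The complement of four lines is not:
entire curves survive on finitely many lines. By Duval's version of Brody's lemma
\cite{D3} these lines carry the Ahlfors currents coming from $X_t$ as $t\to0$.
Each of them is a copy of $\C^*$, which is just the borderline case allowed by
the theorems of \cite{D2,D5} on curves charged by Ahlfors currents. The main work
is to exclude this case. We borrow from \cite{D2,D5} the idea of lifting pieces
of a charged curve and gluing the lifts by an area count. What is new is an
estimate of the way the lifts wind around the curve.

In outline, almost all the area of our discs lies in long \emph{sheets} which
cover the charged lines. Take a rational function $g$ equal to $1$ on one of
these lines and built from linear forms which seldom vanish outside the sheets.
There $g$ nearly omits $0$ and $\infty$, so by Ahlfors' theory it takes the value
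$1$ as often as its area allows. The first main theorem then forbids $g-1$ to
have on average more zeros than poles along the sheets of the line. But the
equation of $X_t$ forces such extra zeros. The same count, together with a
rigidity property of entire functions, lets us add the zeros of $s$ without
creating entire curves other than lines.

\section{Proof of the theorem}

The planes $H_i=(x_i=0)$ meet along ten \emph{double lines} and at ten triple
points, the \emph{corners}. Each double line carries three corners. A projective
coordinate on it is \emph{normal} if it sends them to $0,1,\infty$. Fields
generated by points, and algebraic independence of points, refer to normal
coordinates. By symmetry we often work in $H_5$, where we write
$L_i=H_i\cap H_5$ and $c_{ij}=L_i\cap L_j$.

\step{The argument}

A \emph{configuration} is a finite set $P$ of points of the double lines, none of
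them a corner. It is \emph{generic} if its points on any one double line are
algebraically independent over $\Q$, and if the same is true of any subset having
at most two points on each double line. The corners and the points of $P$ are the
\emph{marked points}. A \emph{special line} is a line of some $H_i$, other than a
double line, through two marked points. Its \emph{ends} are the points outside
$P$ where it meets the double lines. A special line through two corners is a
\emph{diagonal}.

\begin{fact}\label{ends}
If $P$ is generic, a special line has exactly two marked points and two ends. A
common end of two special lines is a corner.
\end{fact}

A special line meets each double line at most once, so a third marked point on it
would give a forbidden algebraic relation. Counting its intersections with the
four double lines of its plane leaves two ends. Suppose that two special lines
share an end which is not a corner. They have no other common point and each
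contains a point of $P$. Moving this point on the first line moves the end of the
first line and not that of the second. The coincidence is thus again a forbidden
relation.

\medskip
An entire curve $f$ in $H_5$, not contained in any $L_i$, is \emph{admissible}
for $P$ if it meets the $L_i$ only at points of $P$, and transversally. The last
word means that if $f(\zeta)=q\in L_i$, then $(\ell/x_i)\circ f$ is holomorphic
at $\zeta$ for each linear form $\ell$ vanishing at $q$. We say that $P$ is
\emph{good} in $H_5$ if every admissible curve lies in a line, and similarly in
the other planes. The empty configuration is good by Borel's theorem \cite{Bo}.

We need one more property. Let $E$ be a finite subset of a double line, without
corners, and $u$ a normal coordinate. Write $u(q)=e^{2\pi iz_q}$ for $q\in E$ and
consider the equations
\begin{equation}\label{rigid}
\prod_{q\in E}\ \prod_{m\in\Z}\Bigl(1-\frac1{(j-m-z_q)^2}\Bigr)^{b_q(m)}=1
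\qquad(j\in\Z)
\end{equation}
in the unknown sequences $b_q:\Z\to\{0,1\}$. A constant sequence contributes a
factor $1$. We call $E$ \emph{rigid} if, for each normal coordinate,
\eqref{rigid} forces all the $b_q$ to be constant. The empty set is rigid. The
next lemma, like the two others, is proved at the end of the paper.

\begin{lemma}\label{Lrigid}
Let $E$ be rigid.

{\rm a)} Let $Y$ be an entire function of order less than $2$, equal to $1$ on
$\Z$, whose zeros are simple and lie in $\bigcup_q(z_q+\Z)$. Then there are
$k\in\Z$ and $I\subset E$ such that
\begin{equation}\label{model}
Y(z)=u^k\prod_{q\in I}\frac{u-u(q)}{1-u(q)},\qquad u=e^{2\pi iz}.
\end{equation}

{\rm b)} The set $E$ remains rigid if we add at most one point near each corner,
provided that the new points are close enough to the corners and algebraically
independent over $\Q$.
\end{lemma}

The theorem follows from this lemma and two propositions.

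\begin{proposition}\label{add}
Let $P$ be a generic configuration, good in $H_5$, whose traces on $L_2,L_3,L_4$
are rigid. Let $\kk_0$ be the field generated by these traces. Let
$J\subset\{2,3,4\}$ and, for $j\in J$, let $p_j=p_{j,n}\neq c_{1j}$ be points of
$L_1$ tending to $c_{1j}$. Put $\tau_j=(x_j/x_i)(p_j)$ for some
$i\in\{2,3,4\}\setminus\{j\}$. Assume that for $j\ne j'$ in $J$ the ratio
$\tau_j/\tau_{j'}$ tends to a number transcendental over $\kk_0$. Then
$P\cup\{p_j,\ j\in J\}$ is good in $H_5$ for large $n$.
\end{proposition}

The choice of $i$ only affects the sign of the limits. When $J$ has one element
the assumption on the ratios is empty.

\begin{proposition}\label{smooth}
Let $s$ be a form of degree $5$ which does not vanish at the corners. Assume that
its zeros on the double lines are simple and make up a generic configuration $P$,
good in the five planes. Then $X_t$ contains no entire curve for small $t\neq0$.
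\end{proposition}

We now construct such a form. Represent each corner $c$ by a vector whose two
nonzero coordinates $x_i$ are $1$ and $-1$, and prescribe ten algebraically
independent values $s(c)$. We define $s$ on the double lines in turn. The
configuration of the zeros already chosen will stay generic, good in each plane,
and rigid on each double line.

Let $L_1$ be the next line and $\kk'$ the field generated by the values $s(c)$
and by the points already chosen. Only the two planes through $L_1$ are
concerned. By Proposition \ref{add} and Lemma \ref{Lrigid} b) we can add a point
$e\in L_1$, then a point $e'\in L_1$, algebraically independent over $\kk'$. Let
$Q$ be a quadratic form on $L_1$ vanishing at $e,e'$, and $s_1$ a cubic form with
$Qs_1=s(c)$ at the three corners, both defined over $\kk'(e,e')$. We set
$$s|_{L_1}=Q\,(s_1+Kx_2x_3x_4),$$
where $K$ is transcendental over $\kk'(e,e')$. As $K\to\infty$ the last three
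zeros tend to the three corners, with $\tau_j\sim\pm s(c_{1j})/(KQ(c_{1j}))$. The
limits of the ratios are nonconstant homographic functions of $e'$ over
$\kk'(e)$, hence transcendental over $\kk'$. So goodness and rigidity persist for
large $K$, once genericity is checked.

The five zeros generate over $\kk'$ a field of transcendence degree $3$. Any
three of them, together with the values at the corners, determine $s|_{L_1}$.
Hence any three are algebraically independent over $\kk'$. The field generated
over $\Q$ by the five zeros also contains the ratios of the three values
$s(c_{1j})$, so it has transcendence degree $5$. The new configuration is
therefore generic.

It remains to extend $s$ to $\PP^3$. A combination of the monomials $x_i^4x_j$
takes the prescribed values at the corners. Adding $x_2x_3x_4$ times a quadratic
form corrects it on $L_1$ and leaves it unchanged on the other double lines. We
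do this for each double line. Proposition \ref{smooth} then gives the first
assertion of the theorem, and the second follows by openness.

\medskip
We first develop the tools common to both propositions.

\step{Choosing discs}

Both proofs are by contradiction and start from a sequence $f_n$ of entire curves
in $\PP^2$ or $\PP^3$. We pass to subsequences freely. A \emph{limit curve} is an
entire curve which is a locally uniform limit of maps $f_n\circ r_n$ along a
subsequence, the $r_n$ being holomorphic functions on discs exhausting $\C$. We
will be in the following situation.

\medskip\noindent
(H) \emph{Every limit curve lies in a line of a finite set $\mathcal Z$. Each
$Z\in\mathcal Z$ has two distinguished points, its ends, and a coordinate
$u_Z=\ell'/\ell''$, where the linear forms $\ell',\ell''$ vanish on $Z$ exactly at
the first and at the second end. For large $n$, the curve $f_n$ does not meet
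$(\ell'\ell''=0)$ in a fixed neighbourhood $V_Z$ of $Z$.}

\begin{fact}\label{normal}
If the $r_n$ are holomorphic functions on a domain and the maps $f_n\circ r_n$
have bounded area, then these maps form a normal family.
\end{fact}

Otherwise the Brody--Zalcman rescaling gives a limit curve of finite area. It is
rational, so it passes through an end of its line. This contradicts (H) by
Hurwitz's theorem.

\medskip
Fix a countable algebraically closed field $\kk\subset\C$ over which all the
fixed data are defined, including the limits of the ratios $\tau_j/\tau_{j'}$.
The coefficients of the forms used below are fixed rational functions over $\kk$
of the parameters $\tau_j$ or $t$, which depend on $n$. Only countably many
sequences of forms can occur in this way.

Normalize the Fubini--Study form $\omega$ so that lines have area $1$. On the
source of $f_n$ we write $g$ for $g\circ f_n$. We put
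$A(g,\Omega)=\int_\Omega g^*\omega$, and $N(g=b,\Omega)$ is the number of
solutions of $g=b$ in $\Omega$, with multiplicities.

We can choose finite disjoint unions $\Delta_n$ of discs of the source, of total
area $a_n\to\infty$ for $f_n$, with the following properties. We omit $\Omega$
when it is $\Delta_n$. Let $F$ be a form of degree $d$ and $g$ a quotient of two
such forms. Then
\begin{gather}
\length f_n(\partial\Delta_n)=o(a_n),\qquad
\length g(\partial\Delta_n)=o(a_n),\label{len}\\
N(F=0)\le da_n+o(a_n),\quad A(g)\le da_n+o(a_n),\quad
N(g=1)\le A(g)+o(a_n),\label{fmt}
\end{gather}
whenever the quantities are defined and the equations are not satisfied
identically. In $\PP^2$ let moreover $Z$ be a line not containing $f_n$. Let $c$
run over at most two fixed points of $Z$ omitted by $f_n$, and let $v_c$ be the
projection from $c$. Then the number of intersections with $Z$ satisfies
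\begin{equation}\label{fmt2}
N(Z)\le a_n-\sum_c\bigl(a_n-A(v_c)\bigr)+o(a_n).
\end{equation}

This is Nevanlinna's averaging, as in \cite{Bru,Mc}. Fix $n$ and the first $n$
conditions in an enumeration. Compute each quantity on the disc of radius $r$ and
integrate against $dr/r$ on $[1,R]$. Then \eqref{fmt} holds up to a constant by
the first main theorem. So does \eqref{fmt2}, because the distance to $Z$ is at
most a constant times the product of the distances to the points $c$, and the
proximity function of $c$ is the difference of the characteristics of $f_n$ and
$v_c$. Next let $\alpha(r)$ be the sum of the areas of $f_n$ and of the functions
involved, and $\mathcal T(R)=\int_1^R\alpha\,dr/r$. It is comparable to the
characteristic of $f_n$. By the Cauchy--Schwarz inequality the integrated lengths
are $O(\sqrt{\alpha(R)\log R})$. Now $\alpha(R)\log R=d\mathcal T/d\log\log R$ is
at most $\mathcal T^{3/2}$ for arbitrarily large $R$. Take such an $R$ and replace
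the integral by a fine Riemann sum with constant step in $\log r$. The discs of
this sum make up $\Delta_n$.

The currents $(f_n)_*[\Delta_n]/a_n$ tend to an Ahlfors current $T$. We use
Duval's theorem \cite{D3} in the form given in the introduction of that paper,
which covers finite unions of discs. If $T$ charges a compact set, there are
reparametrizations $f_n\circ r_n$ whose areas are bounded on the compact subsets
of $\C$ (or of $\C^*$) and which converge, off a discrete set, to a nonconstant
map meeting this compact set. By Fact \ref{normal} this map (composed with the
exponential in the second case) is a limit curve. So $T$ is supported by the
lines of $\mathcal Z$. As it is positive and closed,
$$T=\sum_{Z\in\mathcal Z}\nu_Z[Z],\qquad\nu_Z\geq0,\qquad\sum\nu_Z=1.$$
In both propositions we will show that all the $\nu_Z$ vanish.

\step{Building sheets}

Let $D_1,\dots,D_q$, with $q\geq3$, be disjoint closed Jordan domains of $\PP^1$.
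Let $\Omega$ be a finite disjoint union of compact plane domains, and $g$ a
meromorphic function near $\Omega$. All boundaries are piecewise analytic. An
\emph{island} is a component of some $g^{-1}(D_j)$ which does not meet
$\partial\Omega$. Let $\chi^-(\Omega)$ be the sum of $\max(0,-\chi)$ over the
components of $\Omega$. Ahlfors' theorem (\cite{Ah}, see \cite[Ch.~VI]{Ts}) says
that
\begin{equation}\label{ahl}
\#\{\text{islands}\}\ \geq\ (q-2)A(g,\Omega)-\chi^-(\Omega)
-C\length g(\partial\Omega),
\end{equation}
where $C$ depends only on the $D_j$. Under (H) it can be localized in the target.

\begin{lemma}\label{Lisl}
Let $v$ be a quotient of two fixed linear forms and $\mu$ the limit of the
measures $(f_n)_*(v^*\omega|_{\Delta_n})/a_n$. Let $E$ be a point or a line and
$U$ an open neighbourhood of $E$. Then at least $((q-2)\mu(E)-o(1))a_n$ islands
of $v$ in $\Delta_n$ over $D_1,\dots,D_q$ are mapped into $U$ by $f_n$.
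\end{lemma}

Write $Q_m$ for the square $[-m,m]^2\subset\C$.

\begin{fact}\label{sheets}
Let $\nu_Z>0$. There are $m_n\to\infty$ and $(\nu_Z+o(1))a_n$ distinct
holomorphic maps $\varphi$ from $Q_{m_n}$ to the interior of $\Delta_n$ such that
$u_Z\circ f_n\circ\varphi(z)=e^{2\pi iz}$. The images of the $f_n\circ\varphi$
lie in neighbourhoods $U_n$ shrinking to $Z$.
\end{fact}

Apply Lemma \ref{Lisl} to $E=Z$, to $v=u_Z$, and to a closed Jordan domain
$D\subset\C^*$ together with two small discs around $0$ and $\infty$. By (H) no
island over the last two is mapped into $V_Z$. If $U_n$ shrinks slowly enough, we
get at least $(\nu_Z-o(1))a_n$ islands over $D$ mapped into $U_n$. Computing
areas with $T$ shows that the sum of their degrees is at most $(\nu_Z+o(1))a_n$.
So their number is $(\nu_Z+o(1))a_n$, and all but $o(a_n)$ have degree $1$.

Use this for the images $D,D'$ under $e^{2\pi iz}$ of
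$[-\frac13,\frac13]\times[-m,m]$ and of its translate by $\frac12$, and for the
two components of $D\cap D'$. An island of degree $1$ over $D$ or $D'$ contains
one island over each of these components. Comparing the numbers, all but $o(a_n)$
of the islands over $D$ continue on both sides into islands of degree $1$ over
$D'$, and conversely. Continuation is injective, so all but $o(a_n)$ can be
continued $2m$ times in both directions. This gives the maps on $Q_m$. Finally we
let $m$ grow slowly with $n$.

\medskip
We call the maps $\varphi$ the \emph{sheets} of $Z$. The $f_n\circ\varphi$
converge on compact sets, uniformly in $\varphi$, to the parametrization of $Z$
by $u_Z=e^{2\pi iz}$. Fix $\theta\in(0,1)$ such that no element of $\kk^*$ has
argument $2\pi\theta$, and put $R_M=[\theta-1,\theta]\times[-M,M]$. The sets
$\varphi(R_M+j)$, $j\in\Z$, are the \emph{cells} of height $M$ of the sheet. We
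only use them with $M$ and $j$ bounded and $n$ large.

Cells of different lines are then disjoint, since $f_n$ would have two tangents
at a common point. If two sheets of the same line satisfy
$\varphi(z)=\varphi'(z')$, then $z-z'\in\Z$ and the sheets agree up to this
translation, because $u_Z$ is a local coordinate there. So two cells are equal,
disjoint, or adjacent along their vertical sides.

\step{Counting on sheets}

A fixed linear form $\ell$ is \emph{tame} if the points of $f_n(\C)$ where it
vanishes lie in a fixed hypersurface containing no end. A \emph{test function} is
a function $g=\kappa_n\prod\ell_j^{k_j}$, with $\kappa_n\ne0$, $\sum k_j=0$ and
the $\ell_j$ tame, which is not identically $1$ on $f_n$.

Let $G\in\kk(u)\cup\{\infty\}$, and consider a family of sheets for each $n$. We
say that $g$ has \emph{profile} $G$ on this family if $g\circ f_n\circ\varphi$
tends to $G(e^{2\pi iz})$, uniformly in $\varphi$, on the compact sets where
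$e^{2\pi iz}$ avoids a fixed finite subset of $\kk$. The profile is
\emph{transverse} if $G(0)\neq1$ and $G(\infty)\neq1$. The heart of the proof is
the next statement.

\begin{proposition}\label{count}
Let $g_1,\dots,g_r$ be test functions and $\epsilon,M_0>0$. The following cannot
hold for every $\eta>0$. After discarding at most $\eta a_n$ sheets, the others
split into finitely many families such that:

{\rm (i)} the first family has at least $\epsilon a_n$ sheets, each $g_i$ has
profile $1$ on it, and for any $M\geq M_0$ and $j\in\Z$ its cells
$\Gamma=\varphi(R_M+j)$ satisfy, for large $n$,
$$\sum_i\bigl(N(g_i=1,\Gamma)-N(g_i=\infty,\Gamma)\bigr)\geq1;$$

{\rm (ii)} on each other family, every $g_i$ has a transverse profile.
\end{proposition}

Take $\eta$ small, then $M$ large, then an integer $m$ large, and finally $n$
large. The constants in $O(\eta)$ do not depend on these choices. Let $W$ be the
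union of the cells $\varphi(R_M+j)$, $|j|\le m$, of the remaining sheets, and
$\Omega$ the closure of $\Delta_n\setminus W$. Distinct sheets have distinct
central cells, and each cell has area at least $1-\eta$. So $W$ has
$(1+O(\eta))a_n$ cells and $\Omega$ has area $O(\eta)a_n$ for $f_n$. A component
of $W$ is either an annulus or a rectangle made of more than $2m$ cells. There
are at most $a_n/m$ rectangles.

\medskip\noindent
\emph{The topology of $\Omega$.} Consider a component of $\Omega$ which is a disc
but not a component of $\Delta_n$. It is bounded by a circle of an annulus of
$W$. This circle is mapped close to an end of a line $Z$, and $u_Z$ has nonzero
winding number on it. So the disc contains a zero or a pole of $u_Z$, which by
(H) is mapped outside $V_Z$. By Lelong's inequality the area of the disc is
bounded below by a fixed constant. Hence there are $O(\eta)a_n$ such discs. Since
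$\chi(\Omega)$ is $\chi(\Delta_n)$ minus the number of rectangles, we get
$\chi^-(\Omega)=O(\eta)a_n$.

\medskip\noindent
\emph{The count on $\Omega$.} Let $g$ be one of the $g_i$. A hypersurface of
degree $d$ containing no end meets each cell $d$ times. By \eqref{fmt} it meets
$\Omega$ only $O(\eta)a_n$ times. So $g$ has $O(\eta)a_n$ distinct zeros and
poles in $\Omega$. The image under $g$ of a horizontal side of a cell has length
at most $\eta$, as $M$ is large and the profiles are finite in number. The images
of the vertical sides have lengths bounded independently of $m$, and at most
$2a_n/m$ of these sides lie in $\partial\Omega$. With \eqref{len} this gives
$\length g(\partial\Omega)=O(\eta)a_n$. Apply \eqref{ahl} to three fixed discs
around $0,1,\infty$. We obtain
$$N(g=1,\Omega)\geq A(g,\Omega)-O(\eta)a_n.$$

\noindent
\emph{The count on the cells.} Let $\beta_b$ be a primitive of $\omega$ on
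$\PP^1\setminus\{b\}$. If $g\neq b$ on the boundary of a cell $\Gamma$, then
$$A(g,\Gamma)-N(g=b,\Gamma)=\int_{\partial\Gamma}g^*\beta_b.$$
For a transverse profile $G$ take $b=1$. By the choice of $\theta$ and $M$ we
have $G\neq1$ on the boundary. In the limit the two vertical sides cancel, and
the horizontal sides give small loops near $G(0)$ and $G(\infty)$. Hence
$N(g=1,\Gamma)\geq A(g,\Gamma)-\eta$. For the profile $1$ take $b=\infty$, which
gives $N(g=\infty,\Gamma)\geq A(g,\Gamma)-\eta$. Adding everything and using (i),
$$\sum_i\bigl(N(g_i=1)-A(g_i)\bigr)\geq(\epsilon-O(\eta))a_n.$$
For small $\eta$ this contradicts \eqref{fmt}, and Proposition \ref{count} is
proved.

\step{Adding points}

We prove Proposition \ref{add}. Suppose that $f_n$ is admissible for
$P\cup\{p_j\}$ and lies in no line. Call the corners $c_{1j}$, $j\in J$,
\emph{active}. In a fixed neighbourhood of the corners, $f_n$ avoids
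$L_2,L_3,L_4$ and meets $L_1$ only at the $p_j$.

Consider a limit curve. If it lies in no $L_i$, then by Hurwitz's theorem it
avoids the corners and is admissible for $P$. So it lies in a line, which is
special by Picard's theorem. If it lies in $L_i$, it omits the three corners of
$L_i$, except perhaps $c_{1i}$ when $i\in J$. So $i\in J$. Therefore (H) holds,
with $\mathcal Z$ made of the special lines of $P$ in $H_5$ and of the $L_j$,
$j\in J$. The ends of $L_j$ are its corners outside $L_1$. Each $u_Z$ is, up to
sign, a quotient of two of the $x_i$, and on $L_j$ we take it normal.

\medskip\noindent
\emph{The sheets of $L_j$.} Take $j=2$, $u=-x_3/x_4$ and $\tau_2=(x_2/x_4)(p_2)$.
We study the function $Y=x_2/(\tau_2x_4)$, which is holomorphic on the sheets of
$L_2$. Near each integer a sheet crosses $L_1$, necessarily at $p_2$, and there
$Y=1$. The zeros of $Y$ are points mapped to some $q\in P\cap L_2$. They belong
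to $z_q+\Z$, and they are simple by transversality.

A point of $\Delta_n$ is covered at most $2m+1$ times by the restrictions of the
sheets to $Q_m$, and $A(Y)\le2a_n$. Given $B$, keep the sheets on which $Y$ has
area at most $Bm^{3/2}$ in $Q_m$ for each power $m\le m_n$ of $2$. Summing over
$m$, we discard only $O(a_n/B)$ sheets.

Along any sequence of remaining sheets the areas of $Y$ are locally bounded. So a
subsequence converges off a discrete set, to a holomorphic function or to
$\infty$. The second case is excluded by the minimum principle near $0$, where
$Y$ takes the value $1$ and has no zero. By the maximum principle the convergence
then holds on all of $\C$. The limit has order at most $3/2$, and Lemma
\ref{Lrigid} a) puts it in the form \eqref{model}. Only finitely many of these
\emph{models} have area at most $B$ in $Q_1$. We assign to each remaining sheet
the model closest to $Y$ on $Q_1$. This splits the sheets into finitely many
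families, and on each of them $Y$ converges to the model. We do the same for the
other charged $L_j$. All the models belong to $\kk_0(u)$.

\medskip\noindent
\emph{The lines $L_j$ are not charged.} Suppose that $L_2$ is. Then one model
$Y_0$, with data $k$ and $I$, is assigned to at least $\epsilon a_n$ sheets of
$L_2$, where $\epsilon>0$ does not depend on the large number $B$. For
$q\in P$ on $L_2,L_3$ or $L_4$, choose a linear form $\ell_q$ over $\kk_0$
vanishing at $q$ and at no end. The forms $\ell_q$ and $x_2,x_3,x_4$ are tame.
Put
$$F=\text{const}\cdot x_3^{k}\,x_4^{1-k-|I|}\prod_{q\in I}\ell_q,\qquad
g=\kappa_n\,x_2/F,$$
where the constant, in $\kk_0$, is such that $F/x_4=Y_0$ on $L_2$, and $\kappa_n$
is such that $g(p_2)=1$. Thus $\kappa_n\tau_2\to1$.

We check that $g$ may be assumed not identically $1$ on $f_n$. If $I$ is not
empty, take two nonproportional choices for one $\ell_q$. They cannot both give
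$g\equiv1$, since $f_n$ lies in no line. If $I$ is empty and $g\equiv1$, then
$f_n$ lies in the curve $\kappa_nx_2/x_4=u^k$. This is not a line, so
$k\neq0,1$, and exchanging $L_3$ and $L_4$ if needed we have $k\geq2$. The points
$u=0,\infty$ of the curve are corners, so by Picard's theorem $f_n$ covers all
its other points. The curve meets $L_1$ where $u^k=\kappa_n(u-1)$. One of these
points tends to $c_{14}$, with $u^{k-1}\sim\kappa_n$. It must be $p_4$. Then
$\tau_2\sim\pm\tau_4^{k-1}$, and $\tau_2/\tau_4$ tends to $0$ or $\pm1$, against
our assumption. So $g$ is a test function.

On the sheets with model $Y_0$ it has profile $1$. For $q\in I$ the form $\ell_q$
has one zero in each cell. As $Y_0$ vanishes at $u(q)$, the cell passes through
$q$, so this zero is cancelled by $x_2$. Thus $g$ has no pole in the cell. It
takes the value $1$ at the point mapped to $p_2$. This is condition (i) of
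Proposition \ref{count}.

We turn to (ii). On the sheets of $L_2$ with another model $Y_1$ the profile is
$Y_1/Y_0$. Each of its values at $0$ and $\infty$ is $0$, or $\infty$, or a
nontrivial monomial in the $u(q)/(u(q)-1)$ or in the $1-u(q)$. It differs from
$1$ since $P$ is generic. On the sheets of $L_3$ with a given model, $g$ is
$\kappa_n\tau_3^{-k}$ times a function with profile $G_0\in\kk_0(u)^*$. If
$k\neq-1$ the factor tends to $0$ or $\infty$. If $k=-1$ it tends to a number
$\kappa$ transcendental over $\kk_0$, and $\kappa G_0$ is again transverse. The
case of $L_4$ is the same. On the special lines the profile is $\infty$. As $B$
is arbitrary, this contradicts Proposition \ref{count}.

\medskip\noindent
\emph{The special lines are not charged.} For a point $y$ let $\nu(y)$ be the sum
of the $\nu_Z$ over the lines through $y$. For a corner $c=c_{ij}$ take
$v_c=x_i/x_j$, and let $e_c$ be the mass at $c$ of the corresponding measure
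$\mu$. Away from $c$ this measure is $T\wedge v_c^*\omega$, of mass $1-\nu(c)$.
Hence
$$1-A(v_c)/a_n\to m_c:=\nu(c)-e_c.$$
Put $m_y=0$ for $y\in P$. If $c=c_{1j}$ is active, let $(w_c+o(1))a_n$ be the
number of points of $\Delta_n$ mapped to $p_j$.

Let $Z$ be a special line. Its marked points $y,y'$ are not both on $L_1$, so we
may assume that $y'$ is not active. Let $Z_n$ be lines through $y'$ tending to
$Z$. Push the intersections of $\Delta_n$ with $Z_n$ forward by $f_n$, divide by
$a_n$, and call $\sigma$ the limit measure. We claim that
\begin{equation}\label{gain}
\sigma(\{y'\})+m_{y'}\geq\nu(y').
\end{equation}
If $y'\in P$, each cell of a line through $y'$ crosses a double line near $y'$,
and so passes through $y'$. If $y'$ is a corner, apply Lemma \ref{Lisl} to
$v_{y'}$, with $E=\{y'\}$ and small discs around $0$, $\infty$ and $v_{y'}(Z)$.
There is no island over the first two near $y'$, so
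$\sigma(\{y'\})\geq e_{y'}$. This proves \eqref{gain}.

By Fact \ref{ends}, a special line $Z'$ missing $y$ and $y'$ meets $Z$ at a point
which is not an end of $Z'$. Each of its cells of large height meets $Z_n$ near
this point. So $\sigma$ has mass at least $1-\nu(y)-\nu(y')+\nu_Z$ outside
$\{y,y'\}$. From \eqref{fmt2} and \eqref{gain} we deduce
\begin{equation}\label{loss}
\sigma(\{y\})\le\nu(y)-\nu_Z,\qquad\text{and}\qquad
\sigma(\{y\})+m_y\le\nu(y)-\nu_Z\quad\text{if }Z_n=Z.
\end{equation}
If $y$ is not active, take $Z_n=Z$. Then \eqref{gain} holds for $y$ as well, and
$\nu_Z=0$.

Let finally $c=c_{1j}$ be active, and let $Z_1,\dots,Z_r$ be the special lines
through it. Let $\sigma_i$ be the measure given by the fixed line $Z_i$. The
second inequality \eqref{loss} reads $\sigma_i(\{c\})\le e_c-\nu_{Z_i}$. Apply
Lemma \ref{Lisl} at $c$ with small discs around $0$, $\infty$ and the $r$ values
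$v_c(Z_i)$. Near $c$, an island over one of the first two contains a point mapped
to $p_j$. Therefore
$$re_c\le w_c+\sum_i\sigma_i(\{c\})\le w_c+re_c-\nu(c),$$
that is $w_c\geq\nu(c)$. Now approach $Z_i$ by the lines joining $p_j$ to its
other marked point. For these lines $\sigma(\{c\})\geq w_c$, and the first
inequality \eqref{loss} gives $\nu_{Z_i}=0$.

All the $\nu_Z$ vanish although their sum is $1$. Proposition \ref{add} follows.

\step{Smoothing the planes}

We prove Proposition \ref{smooth}. Let $f_n$ be an entire curve in $X_t$, where
$t=t_n\neq0$ tends to $0$. The surface $S=(s=0)$ contains no end of a special
line, and $X_t$ meets the planes $H_i$ only along $S$.

A limit curve lies in one of the planes, say $H_5$. It does not lie in a double
line, where it would omit the three corners. The quotient $s/(x_1x_2x_3x_4)$
equals $x_5/t$ on $X_t$, so it has no pole along the $f_n$, nor along the limit
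curve. At a point of $P\cap L_i$ the equations $s$ and $x_i$ give local
coordinates of $H_5$. Thus the limit curve is admissible. It lies in a line,
which is special by Picard's theorem. So (H) holds with $\mathcal Z$ the set of
special lines of the five planes, the $u_Z$ being quotients of the $x_i$. The
forms $x_i$ are tame. For large $n$ none of them vanishes identically on $f_n$,
because $T$ is not supported in $S$.

Let $Z\subset H_5$ be a charged line. On its sheets we normalize the homogeneous
coordinates by setting the denominator of $u_Z$ equal to $1$. Then $x_5/t$ is
holomorphic, and by the maximum principle it converges everywhere to
$$\delta=\frac{s}{x_1x_2x_3x_4}\Big|_Z.$$
Outside the ends, the numerator has five zeros on $Z$ and the denominator at most
two. So $\delta$ has at least three zeros per period. Note also that $x_5=O(t)$
on each cell.

Let $q\in P\cap Z$, say $q\in L_i$. A cell of large height meets $H_i$ near $q$,
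at a point of the curve $S\cap H_i$. This curve is transverse to $H_5$ at $q$.
Hence \emph{the cell passes at distance $O(t)$ from $q$}.

We eliminate the three kinds of special lines in turn. Each time we use a linear
form $\ell$ in general position, and functions $g_\lambda$ depending on a large
integer $\lambda$.

\medskip\noindent
\emph{a) $Z$ contains two points of $P$.} Write $Z=(x_5=h=0)$ and put
$$g_\lambda=\frac{\ell+h+\lambda x_5}{\ell}.$$
Then $\ell(g_0-1)=h$ is $O(t)$ at two points of each cell, near the two points of
$P$. By Fact \ref{ends} no end of another line lies on $Z$. So $g_\lambda\neq1$
at such an end when $\lambda$ is large.

\medskip\noindent
\emph{b) $Z$ contains the corner $c_{12}$ and a point $q$ of $P$.} Put
$$g_0=\alpha\,\frac{x_1}{x_2},\qquad g_\lambda=g_0\,\frac{\ell+\lambda x_5}{\ell},$$
with $\alpha$ such that $g_0=1$ on $Z$. Then $\ell(g_0-1)$ is $O(t)$ at a point
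of each cell near $q$, and it vanishes where $\ell$ does. On a line of $H_1$ or
$H_2$ the profile of $g_\lambda$ is $0$ or $\infty$. On any other line
$Z'\neq Z$ it is $g_\lambda|_{Z'}$. Its value at an end outside $H_5$ differs
from $1$ for large $\lambda$. At an end in $H_5$ other than $c_{12}$ it differs
from $1$ because this end is not on $Z$. If $c_{12}$ is an end of $Z'$, then
$Z'\subset H_5$ and the profile is a constant other than $1$.

\medskip\noindent
\emph{c) Only diagonals are charged, and $Z=(x_5=x_1+x_2=0)$.} Put
$$g_0=\frac{x_1x_4}{x_2x_3}=1-\frac{(x_1+x_2)(x_1+x_3)+x_1x_5}{x_2x_3},\qquad
g_\lambda=g_0\,\frac{\ell+\lambda x_5}{\ell}.$$
Here $g_0=1$ on $Z$ and on the diagonal $(x_5=x_1+x_3=0)$, and we treat the
sheets of both together. Near the point where these diagonals cross, each of
their cells meets $((x_1+x_2)(x_1+x_3)=0)$. There $\ell(g_0-1)=O(t)$. This
function also vanishes where $\ell$ does. On the third diagonal of $H_5$ the
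profile of $g_\lambda$ is $(x_1/x_2)^2$, with values $0$ and $\infty$ at the
ends. On the diagonals of the other planes it is $0$ or $\infty$.

\medskip
In the three cases, for large $\lambda$, the function $g_\lambda$ is a product of
powers of tame forms. It has profile $1$ on the sheets under study and a
transverse profile on those of each other line. On the sheets under study we can
write
$$\ell\,(g_\lambda-1)=t\,(\gamma_n+\lambda\delta_n),$$
with $\gamma_n,\delta_n$ holomorphic and $\delta_n\to\delta$. Choose $M_0$ large.
Translating any cell of height $M_0$ back to $R_{M_0}$, we find that $|\gamma_n|$
is bounded by a fixed constant at two points which tend to two distinct interior
points. Moreover $\delta$ has at least two zeros in the interior of $R_{M_0}$.

\begin{lemma}\label{Ltwo}
Let $\delta\not\equiv0$ be holomorphic on a domain $D$, with at least two zeros.
Let $z_1\neq z_2$ be points of $D$, $C>0$ and $\lambda\in\C$. The following holds
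for every $\lambda'$ of large enough modulus. If $\gamma_n,\delta_n$ are
holomorphic on $D$, $\delta_n\to\delta$, and $|\gamma_n|\le C$ at two points
tending to $z_1$ and $z_2$, then for large $n$ one of $\gamma_n+\lambda\delta_n$
and $\gamma_n+\lambda'\delta_n$ has at least two zeros.
\end{lemma}

Choose large integers $\lambda_1<\dots<\lambda_4$ such that the lemma applies to
each pair. At most one of the $g_{\lambda_i}$ is identically $1$ on $f_n$, since
$x_5$ is not identically $0$. So three of them are test functions. On a cell of
height $M\geq M_0$ of a sheet under study, at least two of the three functions
$\gamma_n+\lambda_i\delta_n$ have two zeros or more, while $\ell$ has exactly
one. Hence the sum in condition (i) of Proposition \ref{count} is at least
$4-3=1$. Conditions (i) and (ii) thus hold without discarding any sheet, which is
impossible.

No line is charged, and this contradiction proves Proposition \ref{smooth}.

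\step{Proof of the lemmas}

\noindent
\emph{Lemma \ref{Lrigid}.} a) By Hadamard's theorem
$Y(z)=e^{\alpha z}\prod_\zeta(1-z/\zeta)e^{z/\zeta}$, where $\zeta$ runs over the
zeros. Therefore
$$1=\frac{Y(j+1)Y(j-1)}{Y(j)^2}=\prod_\zeta\Bigl(1-\frac1{(j-\zeta)^2}\Bigr)
\qquad(j\in\Z).$$
By rigidity the zero set is the union of the $z_q+\Z$ for $q$ in some
$I\subset E$. The quotient of $Y$ by the product in \eqref{model} has no zero,
has order less than $2$, and equals $1$ on $\Z$. So it is $e^{2\pi ikz}$.

b) Fix a normal coordinate and a solution of \eqref{rigid} for the enlarged set.
Suppose first that there is a new point $q$ near $u=1$, and take $z_q$ near $0$.
The logarithm of the modulus of \eqref{rigid} gives
$$\bigl(b_q(j+1)-2b_q(j)+b_q(j-1)\bigr)\log|z_q|=O(1),$$
uniformly in $j$, in the solution and in the new points. For small $z_q$ the
integer in brackets vanishes. So the bounded sequence $b_q$ is constant, and $q$
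drops out of \eqref{rigid}.

For the new points near $0$ and $\infty$, $|\operatorname{Im}z_q|$ is large, so
$\sum_m|m-z_q|^{-2}$ is small. Their contribution to \eqref{rigid} is uniformly
close to $1$. On the other hand, if some $b_q$ with $q\in E$ is not constant, the
contribution of $E$ is for some $j$ at a definite distance from $1$. Indeed we
can translate so that $b_q(0)\neq b_q(1)$, and use the compactness of
$\{0,1\}^{E\times\Z}$ and the rigidity of $E$. So the sequences attached to $E$
are constant and drop out too.

Let $e^{2\pi iz}$ and $e^{-2\pi iz'}$ be the coordinates of the remaining points,
with $\operatorname{Im}z$ and $\operatorname{Im}z'$ large, and let $b,b'$ be
their sequences. Put $K_z(j)=\log(1-(j-z)^{-2})$, with the principal branch.
Since all the sums are small, \eqref{rigid} becomes
$$K_z*b+K_{-z'}*b'=0.$$
Frullani's formula gives
$K_z(j)=\int_0^\infty4\sin^2(\pi\xi)\,e^{2\pi i\xi(z-j)}\,d\xi/\xi$. So for
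$0<\xi<1$
$$\sum_jK_z(j)e^{2\pi ij\xi}=4\sin^2(\pi\xi)\,\Phi_z(\xi),\qquad
\Phi_z(\xi)=\sum_{m\geq0}\frac{e^{2\pi i(\xi+m)z}}{\xi+m}.$$
The function $\Phi_z$ is $e^{2\pi i\xi z}/\xi$ times a function $C^1$-close to
$1$ on $[0,1]$. Hence $|\Phi_z|$ is positive and strictly decreasing. Note that
$K_{-z'}(j)=K_{z'}(-j)$ and that $b,b'$ are real. Taking the Fourier transforms
of our equation and of its conjugate, we get, as distributions on $(0,1)$,
$$\Phi_z(\xi)\,\hat b+\Phi_{z'}(1-\xi)\,\hat b'=0,\qquad
\overline{\Phi_z(1-\xi)}\,\hat b+\overline{\Phi_{z'}(\xi)}\,\hat b'=0.$$
If only one of the two points is present, the transform of its sequence is
supported at $0$, and this bounded sequence is constant. If both are, the
determinant of the system can vanish only at $\xi=\frac12$, by monotonicity. The
transforms are then supported in $\{0,\frac12\}$. So, up to additive constants,
$b(j)=\beta(-1)^j$ and $b'(j)=\beta'(-1)^j$, where
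$\beta,\beta'\in\{0,\pm\frac12\}$ and
$\beta\Phi_z(\frac12)+\beta'\Phi_{z'}(\frac12)=0$. Now
$\Phi_z(\frac12)=2\operatorname{artanh}e^{\pi iz}$. Unless $\beta=\beta'=0$ we
get $e^{\pi iz}=\pm e^{\pi iz'}$, and the product of the coordinates of the two
points is $1$. This is excluded by their algebraic independence.

\medskip\noindent
\emph{Lemma \ref{Lisl}.} Let $\pi$ be a linear map whose kernel defines $E$, and
$d(x)=\|\pi(x)\|/\|x\|$. Fix $\eta>0$, then $\rho>0$ small, so that in particular
$(d\le2\rho)\subset U$. The shell $(\rho\le d\le2\rho)$ has mass $O(\rho^2)$ for
$T$, which is a finite sum of lines. Its mass for $\mu$ tends to $0$ with $\rho$.
By the coarea formula and the Cauchy--Schwarz inequality there are regular values
$\rho_n\in[\rho,2\rho]$ such that $v$ maps the level $(d\circ f_n=\rho_n)$ of
$\Delta_n$ to a curve of length at most $\eta a_n$.

Consider the part of $\Delta_n$ where $d\circ f_n\le\rho_n$. A \emph{hole} is a
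bounded component of the complement of one of its components. Fill in the holes
which are mapped into $U$, and call the result $\Omega$. It is mapped into $U$,
and
$$A(v,\Omega)\geq(\mu(E)-o(1))a_n,\qquad
\length v(\partial\Omega)\le(\eta+o(1))a_n.$$

We claim that the remaining holes have area at least $1/\eta$ if $\rho$ is small
and $n$ large. Suppose the contrary, and uniformize holes of smaller area with
$\rho\to0$ and $n\to\infty$. We get maps $h_n$ on the unit disc, of bounded area,
with $h_n(0)\notin U$ and $d\circ h_n\le2\rho$ on the boundary. Jensen's formula
gives
$$\log d(h_n(0))\le\log2\rho+C\int\log\frac1{|z|}\ h_n^*\omega.$$
By Fact \ref{normal} the derivatives of the $h_n$ are bounded near $0$, so the
integral is bounded. The right-hand side then tends to $-\infty$ and the
left-hand side does not. This proves the claim.

Two holes are disjoint or nested, so at most $\eta a_n$ of the remaining holes
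are minimal for inclusion. A component with $k\geq1$ holes contributes $k-1$ to
$\chi^-(\Omega)$. By induction on the nesting, the sum of these contributions is
at most the number of minimal holes. So $\chi^-(\Omega)\le\eta a_n$, and the
lemma follows from \eqref{ahl} since $\eta$ is arbitrary.

\medskip\noindent
\emph{Lemma \ref{Ltwo}.} If the lemma fails, a diagonal extraction gives
$\gamma_n,\delta_n$ as in the statement and $\lambda_n'\to\infty$ such that both
functions have at most one zero. Put
$\psi_n=(\gamma_n+\lambda\delta_n)/(\lambda_n'-\lambda)$. Then $\psi_n$ and
$\psi_n+\delta_n$ have at most one zero each, and we may assume that these zeros
converge or leave every compact subset of $D$. Off a discrete set,
$\psi_n/\delta_n$ locally omits $0,-1,\infty$ for large $n$. By Montel's theorem
we may assume that $\psi_n$ converges there, to a holomorphic function or to
$\infty$.

Near one of the points $z_1,z_2$ the functions $\psi_n$ have no zero, and they
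take values tending to $0$. By the minimum principle, the minimum of $|\psi_n|$
on a small circle around this point tends to $0$. So the limit is not $\infty$,
and by Hurwitz's theorem it vanishes identically. By the maximum principle
$\psi_n\to0$ on all of $D$. Then $\psi_n+\delta_n$ tends to $\delta$, so it has
at least two zeros for large $n$, a contradiction.

\end{document}
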